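\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{remark}{\sc Remark}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\div{\operatorname{div}}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cQ{\mathcal Q}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\step#1{\smallskip\noindent{\bf #1}}

\title[Sharp well-posedness with surface tension]
{Sharp well-posedness of the free-surface incompressible Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free-surface incompressible Euler equations with surface tension are locally well posed for velocities in $H^s$ and surfaces of class $H^{s+1}$, in every dimension $d\ge2$ and for every $s>d/2+1$. The vorticity and the topology of the bounded fluid domain are arbitrary. Solutions are unique in the class in which they are constructed, depend continuously on the data, and keep any additional regularity. The range is optimal: the conclusion fails at $s=d/2+1$, and in three dimensions it fails for every $0<s\le5/2$.
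\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its background}
For $d\ge2$ and $\sigma>0$, we study the motion of a drop of perfect liquid:
\begin{subequations}\label{euler}
\begin{alignat}{2}
\partial_tu+u\cdot\nabla u+\nabla p&=0&\quad&\text{in }Q,\label{euler.a}\\
\div u&=0&&\text{in }Q,\label{euler.b}\\
p&=\sigma H&&\text{on }\partial Q,\label{euler.c}\\
\partial_t+u\cdot\nabla&\in T(\partial Q)&&\text{on }\partial Q,\label{euler.d}\\
(u(0),\Omega(0))&=(u_0,\Omega_0).\label{euler.e}
\end{alignat}
\end{subequations}
The fluid occupies a bounded connected domain $\Omega(t)\subset\R^d$ with boundary $\Gamma(t)$, and $Q$ and $\partial Q$ are the sets that these sweep out in space-time. The function $H$ is the sum of the principal curvatures of $\Gamma(t)$, positive on spheres.

For $\sigma=0$ and under the Taylor sign condition, the local theory is essentially complete. Wu \cite{Wu} treated irrotational flows, and Lindblad \cite{Li} allowed vorticity. Coutand \& Shkoller \cite{CS} reached $u_0\in H^3$ in 3D. The range $s>d/2+1$ was obtained by Wang, Zhang, Zhao \& Zheng \cite{WZZZ} for graphs, and by Ifrim, Pineau, Tataru \& Taylor \cite{IPTT}, with continuous dependence, for general bounded domains. This is the range known for the Euler equations on $\R^d$, where it is optimal by the work of Bourgain \& Li \cite{BL} and Kim \& Jeong \cite{KJ}.

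For $\sigma>0$, Alazard, Burq \& Zuily \cite{ABZ} reached the corresponding regularity for \emph{irrotational} flows under a graph. In that case dispersive estimates give still lower regularity \cite{dPN}. With vorticity, after work of Schweizer \cite{Sch}, Coutand \& Shkoller \cite{CS} proved existence for $u_0\in H^{4.5}$ and $\Gamma(0)\in H^{5.5}$ when $d=2,3$, and uniqueness with one more derivative. Shatah \& Zeng \cite{SZ1,SZ2} obtained a priori estimates and well-posedness in $H^s\times H^{s+1}$ when $s>d/2+1$ is an integer multiple of $3/2$. For $d=2,3$ their lowest level is $u_0\in H^3$, $\Gamma(0)\in H^4$. To our knowledge this is the best existing result, and it is the setting of the recent papers \cite{HLY,LY}. Disconzi, Kukavica \& Tuffaha \cite{DKT} derived a priori estimates in 3D for $u_0\in H^{2.5+\delta}$. They assume in addition that the normal velocity is in $H^{2.5}$ on the boundary, which is the trace regularity of an $H^3$ field.

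\subsection{Main results}
We describe the surface by a height function. A \emph{collar} consists of a smooth bounded connected domain $\Omega$, with boundary $\Gamma$, and a smooth embedding $Y:\Gamma\times[-\ell,\ell]\to\R^d$. We require that $Y(y,0)=y$, that $Y(y,z)\in\Omega$ exactly when $z<0$, and that $dx=d\mu(y)\,dz$ for a smooth measure $\mu$ on $\Gamma$. For $h:\Gamma\to(-\ell,\ell)$, let $\Omega_h$ be the domain bounded by $\{z=h(y)\}$.

Every bounded connected domain of class $H^{s+1}$, $s>d/2+1$, is some $\Omega_h$ with $h\in H^{s+1}(\Gamma)$ and $|h|\le\ell/2$. To see this, move a smooth approximation of its boundary along a fixed smooth transversal field, and reparametrize the flow lines by volume.

\begin{definition}\label{defsol}
An \emph{$H^s$ solution} on $[0,T]$ consists of a Lipschitz function $h:[0,T]\times\Gamma\to(-\ell,\ell)$, the domains $\Omega(t)=\Omega_{h(t)}$, a continuous field $u$ on $\overline Q$, and a pressure $p$, such that the norms
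\[
\|h(t)\|_{H^{s+1}(\Gamma)},\qquad \|u(t)\|_{H^s(\Omega(t))},\qquad \|p(t)\|_{H^1(\Omega(t))}
\]
are bounded and \eqref{euler} holds, with \eqref{euler.a} understood in distributions.
\end{definition}

\begin{theorem}[Well-posedness]\label{thm1}
Let $d\ge2$, $\sigma>0$ and $s>d/2+1$. Fix a collar and $M>0$. There are $T>0$ and $C$ such that the following hold whenever $|h_0|\le\ell/2$, $\div u_0=0$ in $\Omega_0=\Omega_{h_0}$, and $\|h_0\|_{H^{s+1}(\Gamma)}+\|u_0\|_{H^s(\Omega_0)}\le M$.
\begin{enumerate}
\item There is an $H^s$ solution on $[0,T]$, and
\[
\sup_{t\in[0,T]}\big(\|h(t)\|_{H^{s+1}(\Gamma)}+\|u(t)\|_{H^s(\Omega(t))}+\|p(t)\|_{H^{s-1/2}(\Omega(t))}\big)\le C.
\]
Moreover $h\in C([0,T];H^{s+1}(\Gamma))$, and $u$ has an extension in $C([0,T];H^s(\R^d))$.
\item It is the only $H^s$ solution with these data.
\item Suppose that a sequence of such data satisfies $h_0^j\to h_0$ in $H^{s+1}(\Gamma)$ and, for some extensions, $u_0^j\to u_0$ in $H^s(\R^d)$. Then $h^j\to h$ in $C([0,T];H^{s+1}(\Gamma))$ and, for some extensions, $u^j\to u$ in $C([0,T];H^s(\R^d))$.
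\end{enumerate}
\end{theorem}

\begin{theorem}[Higher regularity]\label{thm2}
If in addition $(u_0,h_0)\in H^{s'}\times H^{s'+1}$ for some $s'>s$, then the solution is an $H^{s'}$ solution on the same interval $[0,T]$.
\end{theorem}

To show that the range of $s$ cannot be enlarged, we allow a much weaker notion of solution. Let $B_\rho$ be the ball of radius $\rho$ about the origin. By a \emph{weak solution near $B_1$} we mean a pair $(u,\Omega(t))$ with the following properties: $\Omega(0)=B_1$, $B_{1/2}\subset\Omega(t)$ and $|\Omega(t)|=|B_1|$; the field $u$ is weakly continuous in $L^2(B_{1/2})$ and solves \eqref{euler.a}--\eqref{euler.b} there in distributions; and the energy $\frac12\int_{\Omega(t)}|u|^2+\sigma\operatorname{Per}\Omega(t)$ never exceeds its initial value.

\begin{theorem}[Optimality]\label{thm3}
Let $\sigma>0$. Suppose that $d\ge2$ and $s=d/2+1$, or that $d=3$ and $0<s\le5/2$. For every $\epsilon>0$ there are $t_0\in(0,\epsilon)$ and a divergence-free $u_0\in C_c^\infty(B_1)$ with $\|u_0\|_{H^s}<\epsilon$, such that every weak solution near $B_1$ on $[0,t_0]$ with initial velocity $u_0$ satisfies $\|u(t_0)\|_{H^s(B_{1/2})}>1/\epsilon$.
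\end{theorem}

Thus at these exponents both the uniform bound and the continuous dependence in Theorem \ref{thm1} fail, arbitrarily close to a ball at rest.

\begin{remark}
In 3D, the conclusions of Theorem \ref{thm1} therefore hold for a given $s>0$ if and only if $s>5/2$. No sign condition on the pressure is needed. The time $T$ depends on $\sigma$, and we do not study the limit $\sigma\to0$.
\end{remark}

\subsection{Method and outline of the paper}
Capillary waves have order $3/2$, so their natural energies occur at Sobolev levels spaced $3/2$ apart. Just above $s=d/2+1$, the coefficients are in general too rough for the next such level to be used.

Our main tool is a linear theory that works at all intermediate levels (Section \ref{seclin}). We write the linear capillary system so that one unknown is transported as a function and the other as a density. Its flow is then symplectic, and the basic energy estimate gives, by duality, an estimate $3/2$ derivatives lower. Interpolation fills the interval between the two. Commuting with the capillary operator itself translates this interval by $3/2$, and repeating this reaches exactly the regularity of the coefficients. No symbolic calculus is needed.

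Several other ingredients come from earlier work. A modified mean curvature was used as the unknown by Shatah \& Zeng \cite{SZ2}. A second-order equation for the height appears in Sun, Wang \& Zhang \cite{SWZ}. The transfer of estimates by an isomorphism, and the scheme for continuous dependence, follow Kato \cite{Ka}.

\smallskip\noindent{\bf Outline.} Sections \ref{secell} and \ref{secfix} reduce \eqref{euler} to a system on a fixed domain. Sections \ref{seclin}--\ref{secuni} prove Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sechigh} and \ref{secopt}.

\subsection{Notation}
Until Section \ref{secopt} we take $\sigma=1$, by rescaling time, and we assume $s>d/2+1$. We set
\[
r=s-\tfrac12,\qquad\text{so that}\qquad r-1>\tfrac12\dim\Gamma\quad\text{and}\quad r>\tfrac32.
\]
Fix a smooth metric on $\Gamma$ with volume $\mu$. Its covariant derivative is $\partial$, and $\langle\cdot,\cdot\rangle$ is the $L^2(\mu)$ pairing. Fix also a large torus $\T^d$ containing $\Omega$ and the collar, and an extension operator $E$ from $\Omega$ to $\T^d$. We write $|\cdot|_\tau$ for the norm of $H^\tau(\Gamma)$, and $\|\cdot\|_\tau$ for that of $H^\tau(\Omega)$ or $H^\tau(\T^d)$. Sobolev spaces on domains are spaces of restrictions. For a field $G$ on $\Omega$, its outward flux through $\Gamma$ per unit of $\mu$ is $G^z=G\cdot\nabla z|_\Gamma$.

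We use the standard product rule in dimension $n$: $H^a\cdot H^b\subset H^c$ if $a+b\ge0$, $c\le\min(a,b)$ and $c<a+b-n/2$. In particular $H^\rho$ multiplies $H^\tau$ if $\rho>n/2$ and $|\tau|\le\rho$. On $\Gamma$ it also gives
\begin{equation}\label{prod}
H^{r-3/2}\cdot H^{r-3/2+\delta}\subset H^{r-2+\delta},\qquad0\le\delta\le\tfrac12.
\end{equation}
Composition with a smooth function is a smooth map on $H^\rho$ for $\rho>n/2$. Composition with, and inversion of, $H^s$ diffeomorphisms are jointly continuous in $H^s$ \cite{IKT}. If $W\in L^\infty(0,T;H^s(\T^d))$, the equation $f_t+W\cdot\nabla f=g$ is well posed in $C([0,T];H^\tau(\T^d))$, with
\begin{equation}\label{transport}
\|f(t)\|_\tau\le C_\tau e^{Ct}\Big(\|f(0)\|_\tau+\int_0^t\|g\|_\tau\Big),\qquad-\tfrac12\le\tau\le s,
\end{equation}
where only $C$ depends on the norm of $W$ \cite[Chapter 3]{BCD}.

Uniform constants will come from the fact that a smooth map is bounded and Lipschitz on compact convex sets.

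\section{Elliptic problems with Sobolev coefficients}\label{secell}

\begin{lemma}\label{ell}
Let $A\in H^\alpha(\Omega)$, $\alpha>d/2$, be symmetric and positive definite on $\overline\Omega$, and let $0\le\beta\le\alpha$.
\begin{enumerate}
\item For $f\in H^{\beta-1}(\Omega)$ and $g\in H^{\beta+1/2}(\Gamma)$, the $H^1$ solution of $\div(A\nabla\psi)=f$, $\psi|_\Gamma=g$, lies in $H^{\beta+1}(\Omega)$.
\item For $f,G\in H^\beta(\Omega)$ and $g\in H^{\beta-1/2}(\Gamma)$ with $\int_\Omega f=\langle g,1\rangle$, the weak solution of $\div(A\nabla\psi+G)=f$, $(A\nabla\psi+G)^z=g$, has $\nabla\psi\in H^\beta(\Omega)$.
\item If $a\in H^\rho(\Gamma)$, $\rho>(d-1)/2$, is a symmetric positive definite tensor, then $L=1-\div(a\,\partial\,\cdot)$ is an isomorphism $H^\tau(\Gamma)\to H^{\tau-2}(\Gamma)$ for $|\tau-1|\le\rho$.
\end{enumerate}
The solution operators are bounded, and depend smoothly on $A$ or $a$ in operator norm.
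\end{lemma}

\begin{proof}
This is classical for smooth coefficients. Write $A=A'+A''$ with $A'$ smooth and $\|A''\|_\alpha$ small. Let $\mathcal RG=\nabla\psi$, where $\div(A'\nabla\psi+G)=0$ with the relevant homogeneous boundary condition. The energy estimate and freezing of coefficients give
\[
\|\mathcal RG\|_0\le C_0\|G\|_0,\qquad\|\mathcal RG\|_\beta\le C_0\|G\|_\beta+C(A')\|G\|_0,
\]
where $C_0$ depends on $A'$ only through its ellipticity bounds. Since $H^\alpha$ multiplies $H^\beta$, we can choose $A'$ so that
\[
\|\mathcal RA''w\|_0\le\tfrac14\|w\|_0,\qquad\|\mathcal RA''w\|_\beta\le\tfrac14\|w\|_\beta+C\|w\|_0.
\]
Then $\mathcal RA''$ is a contraction for the norm $\|w\|_\beta+4C\|w\|_0$, and a Neumann series proves (1) and (2). The same argument proves (3) for $\tau\ge1$, and duality gives the remaining range. Smooth dependence follows by expanding in a Neumann series about a given coefficient.
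\end{proof}

Let $\psi_g$ solve $\div(A\nabla\psi_g)=0$, $\psi_g|_\Gamma=g$. Define the Dirichlet-to-Neumann operator $\cN$, and an invertible version $N$ of it, by
\[
\langle\cN f,g\rangle=\int_\Omega A\nabla\psi_f\cdot\nabla\psi_g,\qquad N=\cN+\Pi,\qquad\Pi g=\langle g,1\rangle.
\]
Both are symmetric, and $N$ is coercive on $H^{1/2}(\Gamma)$ because $\Omega$ is connected. Moreover,
\begin{equation}\label{DN}
N:H^\tau(\Gamma)\to H^{\tau-1}(\Gamma)\ \text{ is an isomorphism, smooth in }A\in H^\alpha,\ \text{ for }|\tau-\tfrac12|\le\alpha.
\end{equation}
For $\tau=\alpha+1/2$ this follows from Lemma \ref{ell}, since $\cN g=(A\nabla\psi_g)^z$. Duality and interpolation give the other values of $\tau$.

\section{The Euler equations on a fixed domain}\label{secfix}

\subsection{The change of variables}
Let $\cE h=\chi(z)e^{-z^2(1-\Delta_\Gamma)}h$, where $\chi\in C_c^\infty(-\ell,\ell)$ and $\chi(0)=1$. This extension gains half a derivative. Set
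\[
\cO=\{h:\|\cE h\|_{C^1}\le1/2\}.
\]
Every $h\in\cO$ satisfies $|h|\le\ell/2$. For $h$ in a neighborhood of $\cO$, the map $\Phi:(y,z)\mapsto(y,z+\cE h)$, extended by the identity, is a diffeomorphism of $\R^d$ taking $\Omega$ to $\Omega_h$. In Cartesian coordinates put
\[
J=\det\nabla\Phi,\qquad A=J(\nabla\Phi)^{-1}(\nabla\Phi)^{-T}.
\]
For $\rho\ge r$, the matrix $A\in H^{\rho-1/2}(\Omega)$ is a smooth function of $h\in H^\rho(\Gamma)$. From now on $\cN$ and $N$ are formed with this $A$.

Given $h_*\in H^r$ with $|h_*|<\ell$, we can arrange that $h_*$ lies in the interior of $\cO$. Replace $\ell$ by $\frac12(\ell-\max|h_*|)$, and $z$ by $z-\tilde h(y)$, where $\tilde h$ is smooth and close to $h_*$ in $H^r$. The measure $\mu$ is unchanged, and the new operator $\cE$ does not depend on $\tilde h$. We call this \emph{recentering} the collar.

\subsection{Recovering the velocity}
A \emph{state} is a triple $S=(h,\phi,m)$, where $m$ is a divergence-free field on $\T^d$. The function $\phi$ stands for $h_t$, and $m$ records the vorticity and the circulations. Let
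\[
\cH^\tau=H^{\tau+1}(\Gamma)\times H^{\tau-1/2}(\Gamma)\times H^\tau(\T^d),\qquad\cB_M=\{S:h\in\cO,\ \|S\|_{\cH^s}\le M\}.
\]
Given $S\in\cB_M$, define $\theta=m+\nabla\psi$ on $\Omega$ by
\begin{equation}\label{theta}
\div(A\theta)=\gamma J,\qquad(A\theta)^z=\phi,\qquad\gamma=\langle\phi,1\rangle/|\Omega_h|,
\end{equation}
and put $v=(\nabla\Phi)^{-T}\theta$ and $u=v\circ\Phi^{-1}$. Then $\div u=\gamma$.

Let $V$ be the tangent field on $\Gamma$ formed by the $y$-components of $u$ at $\Phi(y)=Y(y,h(y))$. Let $\mathsf n=\nabla(z-h(y))$, evaluated at the same point. In the volume-preserving coordinates $(y,z)$ we have $J=1+\partial_z\cE h$, and so, for any field $v$ and $\theta=(\nabla\Phi)^Tv$,
\begin{equation}\label{flux}
(A\theta)^z=v\cdot\mathsf n.
\end{equation}
We also set
\begin{equation}\label{W}
W=E\big[(\nabla\Phi)^{-1}(v-\Phi'(h)\phi)\big],
\end{equation}
where $\Phi'(h)$ is the derivative of $h\mapsto\Phi$. By \eqref{theta} and \eqref{flux}, $W=V$ on $\Gamma$. Finally, let $\pi$ solve
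\[
-\div(A\nabla\pi)=J\operatorname{tr}\big[(\nabla v\,(\nabla\Phi)^{-1})^2\big],\qquad\pi|_\Gamma=0,
\]
and define $p$ by $p\circ\Phi=\pi+\psi_{H(h)}$, where $H(h)$ is the curvature of $\partial\Omega_h$ as a function on $\Gamma$. Thus $-\Delta p=\operatorname{tr}(\nabla u)^2$, $p=H$ on the boundary, and $p\circ\Phi\in H^r(\Omega)$.

Now let $S$ depend on time, with $\phi=h_t$, and write
\begin{equation}\label{DP}
\begin{gathered}
D=\partial_t+V\cdot\partial,\qquad\dot V=V_t+V\cdot\partial V,\\
Pf=D^2f-\dot V\cdot\partial f=f_{tt}+2V\cdot\partial f_t+\partial^2f(V,V).
\end{gathered}
\end{equation}
On $\Gamma$ we have $v=D[Y(y,h)]$. Apply $D$ once more and pair the result with $\mathsf n$ and with $\nabla y$. This gives
\begin{equation}\label{acc}
Ph=Dv\cdot\mathsf n-\cQ,\qquad\dot V=Dv\cdot\nabla y-\cQ',
\end{equation}
where $\cQ$ and $\cQ'$ are quadratic forms in $v$ whose coefficients are smooth functions of $(y,h,\partial h)$. We define $F=-(A\nabla\pi)^z-\cQ$.

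\begin{lemma}\label{lip}
For $\tau=s$ and for $\tau=s-3/2$, the map $S\mapsto(v,W,V,F)$ is bounded and Lipschitz on $\cB_M$, from the norm of $\cH^\tau$ to that of
$H^\tau(\Omega)\times H^\tau(\T^d)\times H^{\tau-1/2}(\Gamma)\times H^{\tau-1/2}(\Gamma)$.
\end{lemma}

\begin{proof}
The heights in $\cB_M$ form a compact convex subset of $H^{r+1}$, and of $H^r$. The fields $v,W,V$ are linear in $(\phi,m)$, and $F$ is quadratic in $v$.

For $\tau=s$, use Lemma \ref{ell} with $\alpha=\beta=s$, which requires $h\in H^{r+1}$. It gives $v\in H^s$, and then $\pi\in H^{s+1}$, since $H^{s-1}(\Omega)$ is an algebra.

For $\tau=s-3/2$, use it with $\alpha=s-1$ and $\beta=s-3/2$, so that the operators depend smoothly on $h\in H^r$. This handles $v$ and $W$. The difference of two right-hand sides for $\pi$ is controlled in $H^{s-5/2}$, because $H^{s-1}$ multiplies that space. Hence the difference of the fields $A\nabla\pi$ is controlled in $H^{s-3/2}$. Traces may be taken since $s-3/2>1/2$, and $\cQ$ is handled by the product rule.
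\end{proof}

\subsection{An equivalent system}
We identify vector fields with one-forms, and write $(i_Wdm)_i=W^j(\nabla_jm_i-\nabla_im_j)$. With $\mathbb P$ the Leray projection on $\T^d$, the system is
\begin{subequations}\label{sys}
\begin{align}
Ph+\cN H(h)&=F,\label{sys.a}\\
m_t+\mathbb P(i_Wdm)&=0.\label{sys.b}
\end{align}
\end{subequations}
The initial state associated with $(u_0,h_0)$ is
\begin{equation}\label{S0}
S_0=\big(h_0,\ (A\theta_0)^z,\ \mathbb PE\theta_0\big),\qquad\theta_0=(\nabla\Phi)^T(u_0\circ\Phi).
\end{equation}
The velocity recovered from $S_0$ is $u_0$.

For a given $W\in L^\infty H^s$, equation \eqref{sys.b} has a unique solution in $L^\infty H^s$. It is continuous in $H^s$, and
\begin{equation}\label{mbound}
\|m(t)\|_s\le C_se^{Ct}\|m(0)\|_s.
\end{equation}
Indeed, $\omega=dm$ must solve the Lie transport equation, which has the form
\begin{equation}\label{omega}
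\omega_t+W\cdot\nabla\omega=\nabla W*\omega
\end{equation}
with $*$ bilinear. By \eqref{transport}, this has a unique solution in $CH^{s-1}$. The solution is closed, since $d\omega$ is also Lie transported. Then $m=m(0)-\int_0^t\mathbb P(i_W\omega)$ satisfies $dm=\omega$, and $\|m\|_\tau\simeq\|m\|_{\tau-1}+\|dm\|_{\tau-1}$ for divergence-free fields.

A path $S=(h,h_t,m)$ is \emph{admissible} if it stays in some $\cB_M$ and is Lipschitz in time with values in $\cH^{s-3/2}$. By Lemma \ref{lip}, it then has $v_t\in L^\infty H^{s-3/2}$ and $V_t\in L^\infty H^{r-3/2}$. This justifies \eqref{acc} as an identity in $H^{r-3/2}$.

\begin{proposition}\label{equiv}
An admissible solution of \eqref{sys} with data \eqref{S0} gives an $H^s$ solution of \eqref{euler}. Every $H^s$ solution with $h(t)\in\cO$ arises in this way.
\end{proposition}

\begin{proof}
Since $v=\Phi_t+W\cdot\nabla\Phi$, we have $(u_t+u\cdot\nabla u)\circ\Phi=v_t+W\cdot\nabla v$. The trace of this field is $Dv$, and differentiating $\theta=(\nabla\Phi)^Tv$ gives
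\begin{equation}\label{weber}
(\nabla\Phi)^T(v_t+W\cdot\nabla v)=\theta_t+i_Wd\theta+\nabla\big(\theta\cdot W-\tfrac12|v|^2\big).
\end{equation}

Suppose that \eqref{sys} holds. The right side of \eqref{weber} is a gradient, so $u_t+u\cdot\nabla u=-\nabla q$ with $\nabla q\in H^{s-3/2}$. Taking the divergence yields $\Delta(q-p)=-\gamma'(t)$. By \eqref{acc}, \eqref{flux} and \eqref{sys.a}, the normal derivative of $q-p$ vanishes. Therefore $\gamma'=0$ and $\nabla q=\nabla p$. Since $\gamma(0)=0$, we obtain $\div u=0$. Condition \eqref{euler.d} is the identity $h_t=v\cdot\mathsf n$.

Conversely, take an $H^s$ solution and put $v=u\circ\Phi$ and $\theta=(\nabla\Phi)^Tv$. Then $h_t=v\cdot\mathsf n\in L^\infty H^r$. The pressure solves the Dirichlet problem above, so $v_t\in L^\infty H^{s-3/2}$ and $h_{tt}\in L^\infty H^{r-3/2}$. Define $W$ by \eqref{W} with $\phi=h_t$, and $m$ by \eqref{sys.b} and \eqref{S0}.

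By \eqref{weber}, $(\theta-m)_t+i_Wd(\theta-m)$ is a gradient in $\Omega$. Hence $d(\theta-m)\in L^\infty H^{s-1}(\Omega)$ solves \eqref{omega} with zero data. As $W$ is Lipschitz and tangent to $\Gamma$, an $L^2$ estimate gives $d(\theta-m)=0$. So $(\theta-m)_t$ is a gradient, and hence so is $\theta-m$. Thus $u$ is the velocity recovered from $(h,h_t,m)$, and \eqref{acc} gives \eqref{sys.a}.
\end{proof}

\section{The linear capillary system}\label{seclin}

In this section we are given, on $[0,T]$, a height $h(t)\in\cO$, a symmetric positive definite tensor $a(t)$, and a tangent field $V(t)$. They need not be related to each other. We assume
\begin{equation}\label{K}
|h|_{r+1}+|a|_r+\|a^{-1}\|_{L^\infty}\le K_0,\qquad|h_t|_r+|a_t|_{r-1}+|V|_r+|V_t|_{r-3/2}\le K.
\end{equation}
Constants $C_0$ depend on $K_0$, and constants $C$ on $K_0$ and $K$. We form $N$ from $h$, $L$ from $a$, and $D,\dot V,P$ from $V$. Put
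\[
b=\div V\in H^{r-1},\qquad D'f=f_t+\div(Vf)=(D+b)f.
\]
For $U=(\xi,\zeta)$ let
\begin{gather*}
X_\tau=H^\tau(\Gamma)\times H^{\tau-1/2}(\Gamma),\qquad\Lambda U=(N\zeta,-L\xi),\\
\cT U=(D\xi,D\zeta)-\Lambda U,\qquad\cT'U=(D\xi,D'\zeta)-\Lambda U.
\end{gather*}
The difference $\cT'-\cT$ is bounded on $X_\tau$ for $1\le\tau\le r-1/2$.

Apply Section \ref{secell} with coefficient regularity slightly below that in the first bound of \eqref{K}, so that the coefficients range over compact sets. Since $r>3/2$, we find that $\Lambda:X_\tau\to X_{\tau-3/2}$ and its inverse are bounded by $C_0$ for $-1/2\le\tau\le r$. For $1\le\tau\le r$ they are Lipschitz in $t$, with constant $C$. Taking difference quotients, we see that for $U\in L^\infty X_1$,
\begin{equation}\label{leib}
U_t\in L^1X_{-1/2}\iff(\Lambda U)_t\in L^1X_{-2},
\end{equation}
and that in this case $(\Lambda U)_t=\Lambda U_t+\Lambda_tU$.

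\begin{lemma}[Commutators]\label{comm}
The operators $\dot L=D'L-LD$ and $\dot N=D'N-ND$ satisfy
\[
|\dot Lf|_{\tau-2}\le C|f|_\tau\quad(1\le\tau\le r),\qquad|\dot Nf|_{\tau-1}\le C|f|_\tau\quad(\tfrac12\le\tau\le r).
\]
In these operator norms, $\dot N$ is linear in $(h_t,V)\in H^r\times H^r$ and smooth in $h\in H^{r+1}$.
\end{lemma}

\begin{proof}
For smooth $f$ and $g$, an integration by parts gives
\[
\langle\dot Lf,g\rangle=\langle L_tf,g\rangle-\langle Lf,V\cdot\partial g\rangle-\langle Lg,V\cdot\partial f\rangle=\int_\Gamma(bfg+\dot a\,\partial f\cdot\partial g)\,d\mu,
\]
where
\begin{equation}\label{adot}
\dot a^{ij}=a^{ij}_t+\partial_l(V^la^{ij})-a^{il}\partial_lV^j-a^{jl}\partial_lV^i\in H^{r-1}.
\end{equation}
The product rule gives the first bound.

Extend $V$ linearly to $\tilde V\in H^s(\Omega)$. Then $\tilde V\cdot\nabla\psi_g$ extends $V\cdot\partial g$, so
\[
\langle\cN f,V\cdot\partial g\rangle=\int_\Omega A\nabla\psi_f\cdot\nabla(\tilde V\cdot\nabla\psi_g).
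\]
The derivative of $A\mapsto\cN$ in a symmetric direction $B$ is the form $\int_\Omega B\nabla\psi_f\cdot\nabla\psi_g$, because the variations of $\psi_f$ and $\psi_g$ vanish on $\Gamma$. We now integrate by parts as before. There is no boundary term, since $\tilde V$ is tangent to $\Gamma$, and we obtain
\[
\langle(D'\cN-\cN D)f,g\rangle=\int_\Omega\dot A\nabla\psi_f\cdot\nabla\psi_g.
\]
Here $\dot A\in H^{s-1}(\Omega)$ is given by \eqref{adot} with $(A,\tilde V,\nabla)$ in place of $(a,V,\partial)$. Thus $D'\cN-\cN D$ is the derivative of $A\mapsto\cN$ in the direction $\dot A$, and \eqref{DN} applies with $\alpha=s-1$. The contribution of $\Pi$ is $b\,\Pi f+\Pi(bf)$, which obeys the same bound.
\end{proof}

Let $U\in L^\infty X_1$ satisfy the conditions in \eqref{leib}. Then, as an identity in $X_{-2}$,
\begin{equation}\label{inter}
\cT'\Lambda U=\Lambda\cT U+\cC U,\qquad\cC U=\big((\dot N-bN)\zeta,\,-\dot L\xi\big).
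\end{equation}
By Lemma \ref{comm}, and because $r-1>1/2$, the operator $\cC:X_\tau\to X_{\tau-3/2}$ is bounded by $C$ for $1\le\tau\le r$.

\begin{proposition}\label{lin}
\begin{enumerate}
\item For data in $X_1$ and $G\in L^1X_1$, each of the equations $\cT U=G$ and $\cT'U=G$ has a unique solution in $L^\infty X_1$.
\item The evolution operator $\cU(t,t')$ of $\cT'$ is bounded on $X_\tau$ by $C_0e^{C|t-t'|}$ for $-1/2\le\tau\le r-1/2$.
\item For $1\le\tau\le r$, the solution of $\cT U=G$ satisfies
\begin{gather}
|U(t)|_{X_\tau}\le C_0e^{Ct}\Big(|U(0)|_{X_\tau}+\int_0^t|G|_{X_\tau}\Big),\label{linest}\\
(\Lambda U)(t)=\cU(t,0)(\Lambda U)(0)+\int_0^t\cU(t,t')(\Lambda G+\cC U)(t')\,dt'.\label{duh}
\end{gather}
If $U(0)\in X_r$ and $G\in L^1X_r$, then $U\in C([0,T];X_r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1. The energy level.}
The form $\mathfrak e(U,U')=\langle L\xi,\xi'\rangle+\langle N\zeta,\zeta'\rangle$ is an inner product on $X_1$, equivalent to the usual one with constants $C_0$. For $U$ smooth in space we have $\mathfrak e(\Lambda U,U)=0$, and therefore
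\[
\frac d{dt}\mathfrak e(U,U)=2\,\mathfrak e(\cT U,U)+\langle\dot L\xi,\xi\rangle+\langle\dot N\zeta,\zeta\rangle.
\]
Solve $\mathfrak e(\cT'U_n-G,\Theta)=0$, with $U_n$ and the test functions $\Theta$ having components in the span of the first $n$ eigenfunctions of $\Delta_\Gamma$. The identity above and Lemma \ref{comm} give \eqref{linest} for $U_n$, with $\tau=1$. A weak limit $U\in L^\infty X_1$ satisfies $\Lambda(\cT'U-G)=0$ in distributions, with $\Lambda U_t$ read as $(\Lambda U)_t-\Lambda_tU$. By \eqref{leib}, it solves $\cT'U=G$. The construction works from any initial time and in either time direction.

\step{Step 2. Duality.}
The form $\varpi(U,U')=\langle\xi,\zeta'\rangle-\langle\zeta,\xi'\rangle$ identifies $X_{-1/2}$ with the dual of $X_1$. For $U,U'\in L^\infty X_1$ with time derivatives in $L^1X_{-1/2}$,
\[
\frac d{dt}\varpi(U,U')=\varpi(\cT'U,U')+\varpi(U,\cT'U').
\]
This holds because $L$ and $N$ are symmetric and $\frac d{dt}\langle f,g\rangle=\langle Df,g\rangle+\langle f,D'g\rangle$. Pairing with the backward solutions from Step 1 proves uniqueness for $\cT'$. Part (1) for $\cT$ follows by bounded perturbation.

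The same identity gives $\varpi(\cU(t,t')U,U')=\varpi(U,\cU(t',t)U')$. So $\cU$ extends to $X_{-1/2}$ with the bound in (2). Interpolation proves (2) for $-1/2\le\tau\le1$. By density, Duhamel's formula still produces solutions in these spaces.

\step{Step 3. Raising the regularity.}
Let $1\le\tau\le r$, and suppose that (2) holds for $\tau-3/2$. The Volterra equation
\[
Z(t)=\cU(t,0)(\Lambda U)(0)+\int_0^t\cU(t,t')\big(\Lambda G+\cC\Lambda^{-1}Z\big)(t')\,dt'
\]
has a solution $Z\in L^\infty X_{\tau-3/2}$. By \eqref{leib} and \eqref{inter}, $\Lambda^{-1}Z$ solves $\cT U=G$, so it equals $U$. This proves \eqref{duh}, and Gronwall's inequality gives \eqref{linest}. If $\tau\le r-1/2$, bounded perturbation then gives (2) for $\tau$. The interval in Step 2 has length $3/2$, so finitely many repetitions cover all the stated values of $\tau$.

Finally, for $Z_0\in X_{r-1/2}$, the function $\cU(\cdot,t')Z_0$ is bounded in $X_{r-1/2}$ and Lipschitz in $X_{-1/2}$. It is therefore continuous in $X_{r-3/2}$. By density the same is true for $Z_0\in X_{r-3/2}$, and \eqref{duh} gives the last assertion.
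\end{proof}

We use this result in two second-order forms.

\begin{proposition}\label{second}
\begin{enumerate}
\item If $(\xi,\xi_t)\in L^\infty(H^{r+1}\times H^r)$ and $P\xi+NL\xi=f$, then
\[
|\xi(t)|_r+|\xi_t(t)|_{r-3/2}\le Ce^{Ct}\Big(|\xi(0)|_r+|\xi_t(0)|_{r-3/2}+\int_0^t|f|_{r-3/2}\Big).
\]
\item Let $R\in L^\infty H^{r-2}$. For data in $H^{r-1/2}\times H^{r-2}$, the equation $Pk+LNk=R$ has a unique solution with $(k,k_t)$ bounded in that space. The pair $(k,k_t)$ is continuous there, and
\[
|k(t)|_{r-1/2}+|Dk(t)|_{r-2}\le C_0e^{Ct}\Big(|k(0)|_{r-1/2}+|Dk(0)|_{r-2}+\int_0^t|R|_{r-2}\Big).
\]
Moreover, $Z=(Nk,Dk)\in X_{r-3/2}$ satisfies
\begin{equation}\label{Z}
\begin{gathered}
Z(t)=\cU(t,0)Z(0)+\int_0^t\cU(t,t')\cF(t')\,dt',\\
\cF=\big((\dot N-bN)k,\ R+\dot V\cdot\partial k+b\,Dk\big).
\end{gathered}
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $|\dot V|_{r-3/2}\le C$. For (1), put $\zeta=N^{-1}D\xi$. Then
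\[
\cT(\xi,\zeta)=\big(0,\ N^{-1}[f+\dot V\cdot\partial\xi-(\dot N-bN)\zeta]\big).
\]
The bracket is bounded in $H^{r-3/2}$ by $|f|_{r-3/2}+C|(\xi,\zeta)|_{X_r}$. Apply \eqref{linest} with $\tau=r$ and Gronwall's inequality.

For (2), put $U=(\xi,\zeta)=(-L^{-1}Dk,k)$, so that $\Lambda U=Z$. The equation for $k$ says that $\cT'Z=\cF$. By \eqref{inter}, it is equivalent to
\[
\cT U=\big(-L^{-1}[R+\dot V\cdot\partial\zeta+(\dot L-bL)\xi],\ 0\big),
\]
whose second component is the relation $D\zeta=-L\xi$. By \eqref{prod} and Lemma \ref{comm}, the bracket is bounded in $H^{r-2}$ by $|R|_{r-2}+C|U|_{X_r}$. So this system is a bounded perturbation of the one in Proposition \ref{lin}(3) with $\tau=r$, and all the assertions follow.
\end{proof}

\section{The equation for the curvature}\label{seccurv}

The area of $\partial\Omega_h$ is $\int_\Gamma\mathcal A(y,h,\partial h)\,d\mu$, where $\mathcal A(y,z,q)=|\nabla z-q_i\nabla y^i|$. The function $\mathcal A$ is smooth, and $\mathcal A_{qq}$ is positive definite. Since $dx=d\mu\,dz$, the first variation formula gives $H(h)=\mathcal A_z-\div\mathcal A_q$. Hence
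\[
H'(h)=L_h+c_h,\qquad L_h=1-\div(a_h\partial\,\cdot),\qquad a_h=\mathcal A_{qq},\qquad c_h=\mathcal A_{zz}-\div\mathcal A_{qz}-1.
\]
Set
\[
k=\cK(h)=H(h)+\lambda h.
\]
The map $\cK$ is smooth from $H^r$ to $H^{r-2}$. The set $\cO$ is bounded in $C^1$, so we can fix $\lambda$ such that $\cK'(h)$ is coercive on $H^1$ for all $h\in\cO$. Then, for $h\in\cO\cap H^{r+1}$,
\begin{equation}\label{Kiso}
\cK'(h):H^\tau\to H^{\tau-2}\ \text{ is an isomorphism for }0\le\tau\le r+1.
\end{equation}
Indeed, it is a compact perturbation of $L_h$, and any element of its kernel lies in $H^2$ and so vanishes.

Let $e$ be a smooth vector field on $\Gamma$. Differentiating $k=\cK(h)$ gives
\begin{equation}\label{boot}
L_h\partial_eh=\partial_ek+\varrho_e(h),
\end{equation}
where $\varrho_e(h)$ is affine in $\partial^2h$, with coefficients smooth in $(y,h,\partial h)$. By density this holds for $h\in H^r$.

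\begin{lemma}\label{recover}
If $h$ ranges over a compact subset of $\cO\cap H^r$ and $k$ is bounded in $H^{r-1/2}$, then $h$ is bounded in $H^{r+3/2}$. For $S_1,S_2\in\cB_M$, with $\dot k_i=\cK'(h_i)\phi_i$,
\[
|h_1-h_2|_{r+3/2}+|\phi_1-\phi_2|_r\le C\big(|k_1-k_2|_{r-1/2}+|\dot k_1-\dot k_2|_{r-2}+|h_1-h_2|_{r+1}\big).
\]
\end{lemma}

\begin{proof}
The right side of \eqref{boot} is bounded in $H^{r-2}$. Lemma \ref{ell}(3) with $\rho=r-1$ applies both at $\tau=r-1$, the known regularity of $\partial_eh$, and at $\tau=r$. So $h$ is bounded in $H^{r+1}$. The right side is then bounded in $H^{r-3/2}$, and $a_h$ ranges over a compact subset of $H^{r-1/2}$. A second application bounds $\partial_eh$ in $H^{r+1/2}$. The inequality follows by subtracting two copies of \eqref{boot}, and from \eqref{Kiso}.
\end{proof}

\begin{lemma}\label{curv}
There is a map $S\mapsto R(S)\in H^{r-2}$, bounded and Lipschitz on each $\cB_M$ for the norm of $\cH^s$, such that along every admissible path
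\begin{equation}\label{keq}
Pk+L_hNk-R(S)=\cK'(h)\big[Ph+\cN H(h)-F\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $R_1=Pk-\cK'(h)Ph$. In coordinates, $k=\mathsf k(y,h,\partial h,\partial^2h)$ with $\mathsf k$ affine in $\partial^2h$. Apply the chain rule to $Pk$, using the last expression in \eqref{DP}. The terms containing $h_{tt}$, $\partial^3h_t$ or $\partial^4h$ cancel against those in $\cK'(h)Ph$. What remains comes from the commutators $[P,\partial^\alpha]h$ with $|\alpha|\le2$, from the explicit dependence on $y$, and from products $D\partial^\alpha h\,D\partial^\beta h$ in which $|\alpha|$ and $|\beta|$ are not both $2$.

Each term of $R_1$ is therefore a smooth function of $(y,h,\partial h)$, times factors from the first of the lists
\begin{equation}\label{lists}
\partial^2h,\ \phi,\ \partial\phi,\ V,\ \partial V\in H^{r-1};\qquad\quad\partial^3h,\ \partial^2\phi,\ \partial^2V\in H^{r-2},
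\end{equation}
times at most one factor from the second. Since $H^{r-1}$ multiplies $H^{r-2}$, Lemma \ref{lip} shows that $R_1$ is a bounded Lipschitz function of $S$ with values in $H^{r-2}$. The computation extends from smooth $h$ and $V$ to admissible paths by mollification, as an identity in $H^{r-7/2}$.

Now \eqref{keq} holds with
\begin{equation}\label{R}
R=R_1+\Pi k-(c_h+\lambda)\cN k+\cK'(h)(F+\lambda\cN h).
\end{equation}
Here $F$ and $\cN h$ lie in $H^r$, and $\cN k\in H^{r-3/2}$. Their Lipschitz dependence on $S$ follows from Lemma \ref{lip} and from \eqref{DN} with $\alpha=s$.
\end{proof}

\section{Existence of a fixed-point solution}\label{secex}

\begin{proof}[Proof of Theorem \ref{thm1}(1)]
\step{Step 1. Localization.}
The permitted initial heights form a compact subset of $H^r$. It therefore suffices to find $T$ and $C$ for those $h_0$ in an open $H^r$ neighborhood of one of them, $h_*$. Recenter the collar at $h_*$. By \eqref{Kiso} and the inverse function theorem, $\cK$ has a smooth inverse, with values in $\cO\cap H^r$, on a closed ball about $\cK(h_*)$ in $H^{r-2}$. We take as our neighborhood the image of the open ball of half that radius.

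Let $S_0=(h_0,\phi_0,m_0)$ be given by \eqref{S0}, and put $k_0=\cK(h_0)$ and $k_1=\cK'(h_0)\phi_0$.

\step{Step 2. A compact convex set.}
Let $C_T$ be the set of pairs $(k,m)$ on $[0,T]$ with $\div m=0$, $(k,k_t,m)(0)=(k_0,k_1,m_0)$, and
\[
|k|_{r-1/2}+|k_t|_{r-2}+\|m\|_s\le M_1,\qquad|k_{tt}|_{r-7/2}+\|m_t\|_{s-1}\le M_2.
\]
For large $M_1$ and $M_2$ it contains $(k_0+\Xi^{-1}\sin(t\Xi)k_1,\,m_0)$, where $\Xi=(1-\Delta_\Gamma)^{3/4}$. Fix a small $\epsilon>0$ with $s-\epsilon>d/2+1$. By the Arzel\`a--Ascoli theorem, the convex set $C_T$ is compact for the norm
\begin{equation}\label{weak}
\sup_{[0,T]}\big(|k|_{r-1/2-\epsilon}+|k_t|_{r-2-\epsilon}+\|m\|_{s-\epsilon}\big).
\end{equation}
Below, $C_1$ denotes constants that may depend on $M_1$, and $C_2$ those that may also depend on $M_2$.

Let $(k,m)\in C_T$. If $TM_1$ is small, then $h=\cK^{-1}(k)$ is defined, and $h_t=\cK'(h)^{-1}k_t$. By Lemma \ref{recover} and \eqref{Kiso}, $S=(h,h_t,m)$ stays in $\cB_{C_1}$. Also
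\[
h_{tt}=\cK'(h)^{-1}\big(k_{tt}-\cK''(h)(h_t,h_t)\big)
\]
is bounded by $C_2$ in $H^{r-3/2}$. So $S$ is admissible, and \eqref{K} holds with $a=a_h$ and $K=C_2$. By interpolation,
\[
|h(t)-h_0|_{r+1}+|V(t)-V(0)|_{r-1}\le1
\]
when $T$ is small in terms of $M_1$ and $M_2$. In particular, $K_0$ can be taken independent of $M_1$ and $M_2$.

\step{Step 3. The map.}
With all coefficients computed from $S$, let $(\tilde k,\tilde m)$ solve
\begin{equation}\label{iter}
P\tilde k+L_hN\tilde k=R(S),\qquad\tilde m_t+\mathbb P(i_Wd\tilde m)=0,
\end{equation}
with data $(k_0,k_1,m_0)$. We use Proposition \ref{second}(2), the bound \eqref{mbound}, and $|V\cdot\partial\tilde k|_{r-2}\le C|V|_{r-1}|\tilde k|_{r-1}$. They give
\[
|\tilde k|_{r-1/2}+|\tilde k_t|_{r-2}+\|\tilde m\|_s\le M_0e^{C_2T}(1+C_1T),
\]
with $M_0$ independent of $M_1$ and $M_2$. When the left side is at most $M_1$, the equations \eqref{iter} give $|\tilde k_{tt}|_{r-7/2}+\|\tilde m_t\|_{s-1}\le C_1$. Choose first $M_1\ge2M_0$, then $M_2\ge C_1$, and finally $T$ small. Then $(k,m)\mapsto(\tilde k,\tilde m)$ maps $C_T$ into itself.

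This map is continuous for \eqref{weak}. Indeed, along a convergent sequence the states converge in $C\cH^{s-\epsilon}$. By Lemmas \ref{lip} and \ref{curv} with $s-\epsilon$ in place of $s$, the coefficients and sources in \eqref{iter} converge. Every limit point of the images then solves the limiting linear equations, whose solution is unique.

\step{Step 4. Conclusion.}
Schauder's theorem provides a fixed point. For it, the left side of \eqref{keq} vanishes. The bracket on the right lies in $H^{r-3/2}$, so it vanishes by \eqref{Kiso}. Thus $S$ solves \eqref{sys}, and Proposition \ref{equiv} gives an $H^s$ solution with the stated bounds.

The triple $(k,k_t,m)$ is continuous in $H^{r-1/2}\times H^{r-2}\times H^s$ by the linear theory. Lemma \ref{recover}, applied at two times, gives $S\in C([0,T];\cH^s)$. Hence $v\in C([0,T];H^s(\Omega))$. Extending $v$ to $\R^d$ and composing with $\Phi^{-1}$ gives the required extension of $u$.
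\end{proof}

\section{Uniqueness and continuous dependence}\label{secuni}

\begin{proposition}\label{diff}
Two admissible solutions of \eqref{sys} on $[0,T]$ with values in $\cB_M$ satisfy
\[
\sup_{[0,T]}\|S_1-S_2\|_{\cH^{s-3/2}}\le C(M,T)\,\|S_1(0)-S_2(0)\|_{\cH^{s-3/2}}.
\]
\end{proposition}

\begin{proof}
Let $\xi=h_1-h_2$, and let $\mathsf d(t)=\|S_1-S_2\|_{\cH^{s-3/2}}$. We have $H(h_1)-H(h_2)=L\xi+c\,\xi$, where $L$ and $c$ are the averages of $L_h$ and $c_h$ over the segment from $h_2$ to $h_1$. Subtracting the two equations \eqref{sys.a} gives $P_1\xi+N_1L\xi=f$, with
\[
f=F_1-F_2-(P_1-P_2)h_2-(\cN_1-\cN_2)H(h_2)-\cN_1(c\,\xi)+\Pi\xi.
\]
Each term is bounded in $H^{r-3/2}$ by $C\mathsf d$. For $F_1-F_2$ this is Lemma \ref{lip}. The next term is $V_1-V_2$ times factors bounded in $H^{r-1}$. For the term with $\cN_1-\cN_2$, use \eqref{DN} with $\alpha=s-1$ and $H(h_2)\in H^{r-1/2}$. Finally, $c$ is bounded in the algebra $H^{r-1/2}$.

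The difference $\omega_1-\omega_2$ solves \eqref{omega} with velocity $W_1$ and the additional source $-d(i_{W_1-W_2}\omega_2)$. By Lemma \ref{lip}, this source is bounded in $H^{s-5/2}$ by $C\mathsf d$, and so is $(m_1-m_2)_t$. Since $s-5/2>-1/2$, the estimate \eqref{transport} applies. Together with Proposition \ref{second}(1), it gives $\mathsf d(t)\le C\mathsf d(0)+C\int_0^t\mathsf d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(2)]
Let $[0,t_1]$ be the largest interval on which two $H^s$ solutions agree, and suppose $t_1<T$. Recenter the collar at their common height $h(t_1)$. Both heights are continuous in $H^r$, so they stay in $\cO$ for a short time. By Propositions \ref{equiv} and \ref{diff}, the solutions agree beyond $t_1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(3)]
For large $j$, the data lie in the same neighborhood of Section \ref{secex} as their limit. So the solutions $S_j$ and $S$ stay in a common set $\cB_{M'}$, and $S_j(0)\to S(0)$ in $\cH^s$. By Proposition \ref{diff} and interpolation,
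\begin{equation}\label{low}
S_j\to S\quad\text{in }C([0,T];\cH^{s-\epsilon})\text{ for every }\epsilon>0.
\end{equation}
Let $\mathsf d_j(t)=\|S_j-S\|_{\cH^s}$. By \eqref{keq}, formula \eqref{Z} holds for each solution. Lemma \ref{recover}, \eqref{DN} and \eqref{low} show that, uniformly in $t$,
\begin{equation}\label{top}
\mathsf d_j\le C\big(|Z_j-Z|_{X_{r-3/2}}+\|\omega_j-\omega\|_{s-1}\big)+o(1).
\end{equation}

\step{Step 1. The sources.}
Along a solution, $Dv=-\nabla p\circ\Phi$ on $\Gamma$. So \eqref{acc} expresses $\dot V\in H^{r-3/2}$ as a Lipschitz function of $S\in\cB_{M'}$. Lemmas \ref{lip}, \ref{comm} and \ref{curv}, together with \eqref{prod}, now give
\[
|\cF_j-\cF|_{X_{r-3/2}}+\|\nabla W_j*\omega_j-\nabla W*\omega\|_{s-1}\le C\mathsf d_j.
\]

\step{Step 2. The evolution operators.}
We claim that for fixed $t'$ and $Z_0\in X_{r-3/2}$,
\[
\cU_j(\cdot,t')Z_0\to\cU(\cdot,t')Z_0\quad\text{in }C([0,T];X_{r-3/2}).
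\]
By Proposition \ref{lin}(2) and density, we may assume $Z_0\in X_{r-1/2}$. The sequence is then bounded in $X_{r-1/2}$ and uniformly Lipschitz in $X_{-1/2}$. It is therefore precompact in $CX_\tau$ for every $\tau<r-1/2$, in particular for $\tau=1$ and $\tau=r-3/2$. By \eqref{low}, every limit point solves the limiting equation. The claim follows from Proposition \ref{lin}(1).

The same argument applies to the evolution operators of $\partial_t+W_j\cdot\nabla$ on $H^{s-1}(\T^d)$, since they are uniformly bounded on $H^s(\T^d)$.

\step{Step 3. Conclusion.}
Subtract the Duhamel formulas for $Z_j$ and $Z$, writing
\[
\cU_j\cF_j-\cU\cF=\cU_j(\cF_j-\cF)+(\cU_j-\cU)\cF,
\]
and treat the initial data and equation \eqref{omega} in the same way. Steps 1 and 2, dominated convergence and \eqref{top} give $\mathsf d_j(t)\le o(1)+C\int_0^t\mathsf d_j$. Hence $S_j\to S$ in $C([0,T];\cH^s)$. The convergence of the velocities follows from Lemma \ref{lip} and the continuity of composition.
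\end{proof}

\section{Propagation of higher regularity}\label{sechigh}

\begin{proof}[Proof of Theorem \ref{thm2}]
It is enough to show that an admissible solution on $[0,T]$ with $S(0)\in\cH^{s+\delta}$, $0<\delta\le1/4$, stays bounded in $\cH^{s+\delta}$, because this step can be repeated. By Theorem \ref{thm1} at the level $s+\delta$ and uniqueness, we only need an a priori bound for
\[
\mathsf y(t)=1+\|S(t)\|_{\cH^{s+\delta}}
\]
on intervals where it is bounded. Constants below depend on $T$ and on $\sup_{[0,T]}\|S\|_{\cH^s}$, but not on $\mathsf y$.

The heights range over a compact subset of $H^{r+1+\delta}$. So the elliptic operators used in Lemma \ref{lip} are uniformly bounded at the level $s+\delta$. By linearity in $(\phi,m)$,
\[
\|v\|_{s+\delta}+\|W\|_{s+\delta}+|V|_{r+\delta}\le C\mathsf y.
\]
The inequality $\|fg\|_\tau\le C(\|f\|_{L^\infty}\|g\|_\tau+\|f\|_\tau\|g\|_{L^\infty})$, valid for $\tau\ge0$, then yields
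\[
|F|_{r+\delta}+\|\nabla W*\omega\|_{s-1+\delta}\le C\mathsf y.
\]
The factors in the first list of \eqref{lists} are bounded multipliers on $H^{r-2+\delta}$. Those in the second have norm at most $C\mathsf y$ in that space. By \eqref{R}, it follows that $|R|_{r-2+\delta}\le C\mathsf y$. Lemma \ref{comm} and \eqref{prod} now give $|\cF|_{X_{r-3/2+\delta}}\le C\mathsf y$.

Proposition \ref{lin}(2) covers $X_{r-3/2+\delta}$, and \eqref{transport} covers $H^{s-1+\delta}$, with constants determined at the level $s$. So \eqref{Z} and \eqref{omega} give
\[
|Z(t)|_{X_{r-3/2+\delta}}+\|\omega(t)\|_{s-1+\delta}\le C\mathsf y(0)+C\int_0^t\mathsf y.
\]
Conversely, \eqref{DN}, \eqref{boot} and \eqref{Kiso} give
\[
\mathsf y\le C\big(1+|Z|_{X_{r-3/2+\delta}}+\|\omega\|_{s-1+\delta}\big).
\]
Gronwall's inequality bounds $\mathsf y$.
\end{proof}

\section{Optimality of the Sobolev exponent}\label{secopt}

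We use the following known result on norm inflation in the whole space.

\begin{proposition}[\cite{BL,KJ,Luo}]\label{whole}
Let $(d,s)$ be as in Theorem \ref{thm3}. For every $\epsilon>0$ there are $t_1\in(0,\epsilon)$ and a solution $w$ of the Euler equations on $\R^d$, lying in $C^1([0,t_1];H^\tau)$ for all $\tau$, such that $\|w(0)\|_{\dot H^s}<\epsilon$ and $\|w(t_1)\|_{\dot H^s}>1/\epsilon$.
\end{proposition}

For $d\ge3$ and $s=d/2+1$ this is the norm inflation theorem of Kim \& Jeong \cite{KJ}. For $d=3$ and $0<s<5/2$ it is due to Luo \cite{Luo}. For $d=2$, Bourgain \& Li \cite{BL} construct arbitrarily small $H^2$ data, with bounded compactly supported vorticity, whose Yudovich solution is unbounded in $H^2$ on every interval $(0,t)$. The smooth solutions with mollified data converge to it, so they cannot stay uniformly bounded in $H^2$.

\begin{proof}[Proof of Theorem \ref{thm3}]
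We place a small copy of $w$ at the center of the drop. By density and continuous dependence in high Sobolev norms on $\R^d$, we may assume that $w(0)\in C_c^\infty$. For large $n$ set
\[
\alpha_n=n^{d/2+1-s}\ge1,\qquad u_0^n(x)=\alpha_nn^{-1}w(0,nx),\qquad t_0^n=t_1/\alpha_n.
\]
Then $\|u_0^n\|_{H^s(\R^d)}\to\|w(0)\|_{\dot H^s}<\epsilon$. Suppose that for infinitely many $n$ there is a weak solution $u^n$ near $B_1$ on $[0,t_0^n]$, with data $u_0^n$, such that $\|u^n(t_0^n)\|_{H^s(B_{1/2})}\le1/\epsilon$. Define
\[
w_n(t,x)=\alpha_n^{-1}n\,u^n(t/\alpha_n,x/n)\quad\text{on }B_{n/2},
\]
and extend it by zero. It solves the Euler equations in $B_{n/2}$. By the isoperimetric inequality, the perimeter never falls below its initial value. So the kinetic energy never exceeds its initial value, and
\begin{equation}\label{en}
\|w_n(t)\|_{L^2}\le\|w(0)\|_{L^2}.
\end{equation}

We now use the classical weak-strong argument (see \cite{Lions}). Fix $\delta>0$ and a large $\tau$. By density there are a divergence-free field $\tilde w$ and a function $\tilde p$, both smooth and compactly supported in space, such that
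\[
\|\tilde w-w\|_{C^1H^\tau}\le\delta,\qquad\|\tilde w_t+\tilde w\cdot\nabla\tilde w+\nabla\tilde p\|_{CL^2}\le C\delta,
\]
with $C$ depending only on $w$. For large $n$ their supports lie in $B_{n/2}$. Put $f=w_n-\tilde w$, and note that $\int f\cdot\nabla\tilde p=0$. Testing the equation for $w_n$ with $\tilde w$, and using \eqref{en}, we obtain
\[
\tfrac12\|f(t)\|_{L^2}^2\le\tfrac12\|f(0)\|_{L^2}^2-\int_0^t\!\!\int f\cdot\big(\tilde w_t+\tilde w\cdot\nabla\tilde w+\nabla\tilde p+f\cdot\nabla\tilde w\big).
\]
Gronwall's inequality gives $\|f(t_1)\|_{L^2}\le C\delta$. Since $\delta$ is arbitrary, $w_n(t_1)\to w(t_1)$ in $L^2$.

The scaling preserves the $\dot H^s$ seminorm. So $w_n(t_1)$ agrees on $B_{n/2}$ with a field whose $\dot H^s(\R^d)$ seminorm is at most $1/\epsilon$. Write this seminorm in terms of derivatives and, if $s$ is not an integer, the Gagliardo integral. Lower semicontinuity on each fixed ball then gives $\|w(t_1)\|_{\dot H^s}\le1/\epsilon$, contrary to Proposition \ref{whole}. Hence $u_0=u_0^n$ and $t_0=t_0^n$ have the required property for all large $n$.
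\end{proof}

\end{document}
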